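\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cocycletheorem}[theorem]{Cocycle theorem}
\newtheorem{geometrictheorem}[theorem]{Geometric theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{On essential space-times with an invariant volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in every dimension $n\ge3$, closed Lorentz manifolds whose conformal group is essential and nevertheless preserves a continuous volume. Thus essential does not imply strongly essential. In dimension three the essential flow is minimal and uniquely ergodic.
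\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected pseudo-Riemannian manifold of dimension $n\ge3$. A group of conformal transformations is \emph{essential} if it preserves no smooth metric in the conformal class $[g]$. Choosing a metric in $[g]$ amounts to choosing a volume density. The simplest reason for being essential is therefore that no reasonable measure is preserved. Following Frances \cite{Fr2}, the group is \emph{strongly essential} if it preserves no finite Borel measure that is positive on all non-empty open sets.

For Riemannian metrics the two notions coincide. By the theorem of Ferrand and Obata \cite{Fer,Ob}, the conformal group is compact unless $M$ is the round sphere. A group of M\"obius transformations of the sphere either is relatively compact or collapses an open set to a point.

For Lorentz metrics a conformal group may preserve a volume without being compact, and then one cannot smooth that volume by averaging over the group. This raises the question: \emph{is an essential conformal group always strongly essential?} Our aim is to show that it is not.

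\subsection{Examples}\label{examples}

Throughout, $V=\R^2$, with basis $e_1,e_2$ and determinant form $\omega$, and $E=\R^{n-2}$ is Euclidean. We put $G=SL(2,\R)$ and
\[
d_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
n_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
n^-_t=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
We fix a torsion-free cocompact lattice $\Gamma\subset G$. It is the fundamental group of a closed surface of genus $p\ge2$.

\subsubsection{An essential case: the Einstein universe}

On $V\oplus E\oplus V$ consider the quadratic form of signature $(2,n)$
\[
Q(a,x,b)=|x|^2-2\,\omega(a,b).
\]
Let $\mathcal C$ be its null cone without the origin, and let $\Ein=\mathcal C/\R_{>0}\cong S^1\times S^{n-1}$.

If a map $\sigma$ with values in $\mathcal C$ induces a local diffeomorphism $[\sigma]$ to $\Ein$, then $\sigma^*Q$ is a conformally flat Lorentz metric, and $(\lambda\sigma)^*Q=\lambda^2\sigma^*Q$ for positive functions $\lambda$. Hence, if $r$ is a positive function, homogeneous of degree one, on an open subcone containing the image of $\sigma$, the metric
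\begin{equation}\label{scale}
(r\circ\sigma)^{-2}\,\sigma^*Q
\end{equation}
depends only on $r$ and $[\sigma]$. By Liouville's theorem, a conformal diffeomorphism between connected open subsets of $\Ein$ is the restriction of a unique $\Phi\in O(Q)$. It preserves the metric defined by $r$ if $r\circ\Phi=r$. The whole group $O(Q)$ is strongly essential.

\subsubsection{An inessential case: $SL(2,\R)$}

Let $S$ be the unit sphere of $E$ if $n\ge4$, and $S=\{1\}\subset E=\R$ if $n=3$. The map
\[
\sigma_0:G\times S\to\mathcal C,\qquad \sigma_0(h,\vartheta)=\bigl(he_1,\ \vartheta,\ \tfrac12he_2\bigr),
\]
identifies $G\times S$ with an open subset of $\Ein$. The metric $g_0=\sigma_0^*Q=-\det(dh)+|d\vartheta|^2$ is the product of the anti-de Sitter metric and the round metric. It descends to
\[
M=(\Gamma\backslash G)\times S .
\]
The one-parameter subgroup
\[
\varphi^t(a,x,b)=(a,\,x,\,b+ta)
\]
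of $O(Q)$ induces the horocycle flow $(h,\vartheta)\mapsto(hn_{2t},\vartheta)$ on $M$. Its generator $X_0$ is a lightlike Killing field. We shall use the following classical result.

\begin{fact}[\cite{Hed,Fur}]\label{horo}
The horocycle flow on $\Gamma\backslash G$ is minimal and uniquely ergodic. In particular every $\Gamma$-orbit in $V\setminus\{0\}=G/\{n_t\}$ is dense.
\end{fact}

\subsection{The main result}

Frances \cite{Fr1} constructed many closed conformally flat Lorentz manifolds with essential conformal group. In \cite{Fr2} he found examples that are not conformally flat, in every signature with both indices at least two, and he showed that they are strongly essential. In Lorentz signature, the Lichnerowicz conjecture of D'Ambra and Gromov \cite{DG} predicts that an essential conformal group forces conformal flatness; see \cite{Pec,MP,FM} for results in this direction.

All the essential examples known to us are recognized by the fact that some open set is collapsed. To our knowledge, no closed manifold of any signature was known whose conformal group is essential but not strongly essential.

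\begin{theorem}\label{main}
For every $n\ge3$ and every $\Gamma$ as above, $M=(\Gamma\backslash G)\times S$ carries a smooth conformally flat Lorentz metric $g$ and a nowhere vanishing lightlike conformal vector field $X$ with the following properties.

{\rm(i)} The full group $\Conf(M,g)$ preserves a metric of H\"older class $C^{1/2}$ in $[g]$, hence a continuous positive volume density.

{\rm(ii)} The flow of $X$ preserves no metric of class $C^\alpha$ in $[g]$ with $\alpha>1/2$.

\noindent In particular $\Conf(M,g)$ is essential but not strongly essential. Moreover:

{\rm(iii)} If $n=3$, the flow of $X$ is the identity component of $\Conf(M,g)$. It is minimal and uniquely ergodic, and the density of its invariant measure is nowhere differentiable.

\noindent The pair $(g,X)$ can be chosen arbitrarily $C^\infty$-close to $(g_0,X_0)$.
\end{theorem}

\begin{remark}
Approximate the invariant metric uniformly by smooth metrics of $[g]$. For each $\varepsilon>0$ one gets a smooth metric for which the conformal factors of \emph{all} elements of $\Conf(M,g)$ lie between $1-\varepsilon$ and $1+\varepsilon$.

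Our examples are conformally flat, so they do not decide the Lichnerowicz conjecture. They show that a proof of it cannot deduce unbounded conformal distortion from essentiality alone. They also show that a continuous invariant metric cannot be smoothed without using the hypothesis that the curvature is non-zero.
\end{remark}

\subsection{Ingredients of the proof}

Ghys \cite{Ghy} and Goldman \cite{Gol} deformed the anti-de Sitter structure of $\Gamma\backslash G$ by twisting its holonomy with a homomorphism into a one-parameter subgroup of $G$ acting on the right. That subgroup remains a group of isometries.

The centralizer of $\varphi^t$ in the conformal group is larger than its centralizer in the isometry group. It contains a semidirect product $J$ of $G$ with a Heisenberg group. We deform the holonomy inside $J$, following the Ehresmann--Thurston principle, so the flow persists as a conformal flow.

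The metric $g_0$ is given by the function $r=|x|$. The deformed holonomy moves the subspace $\{x=0\}$, but it preserves a graph $\{x=c(a)\}$. The function $|x-c(a)|$ then defines an invariant metric. The function $c$ is continuous and not smooth, and the minimality of the horocycle flow leaves no room for a smoother choice.

\subsection{A result on cocycles}

A \emph{cocycle} is a map $u:\Gamma\to\Hom(V,E)$ with $u_{\gamma\delta}=u_\gamma+u_\delta\circ\gamma^{-1}$. Equivalently,
\begin{equation}\label{action}
\gamma\cdot(a,x)=\bigl(\gamma a,\ x+u_\gamma(\gamma a)\bigr)
\end{equation}
is an action of $\Gamma$ on $V\oplus E$. The cocycle is a \emph{coboundary} if $u_\gamma=\ell-\ell\circ\gamma^{-1}$ for some linear map $\ell$.

We have $H^0(\Gamma,V^*)=0$, and $H^2(\Gamma,V^*)=0$ by duality. The Euler characteristic then gives $\dim H^1(\Gamma,V^*)=4p-4>0$. So there are cocycles that are not coboundaries. We fix one and call it $u$.

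\begin{cocycletheorem}\label{cocycle}
There is a unique continuous map $c:V\setminus\{0\}\to E$, positively homogeneous of degree one, whose graph is invariant under \eqref{action}, that is,
\begin{equation}\label{equation}
c(\gamma a)=c(a)+u_\gamma(\gamma a)\qquad(\gamma\in\Gamma).
\end{equation}
It is locally of class $C^{1/2}$. For no basis $(a,b)$ of $V$ do we have
\[
c(a+\delta b)-c(a)=o(|\delta|^{1/2})\qquad(\delta\to0).
\]
\end{cocycletheorem}

When $\dim E=1$, the graph of $c$ is the limit curve of a reducible representation of $\Gamma$ in $SL(3,\R)$. These curves, their H\"older continuity and their failure to be Lipschitz were studied by Barbot \cite{Bar}. We include a direct proof of the form we need. It uses the usual rescaling argument for invariant graphs.

\subsection{A geometric result}

\begin{geometrictheorem}\label{geometric}
There are a smooth family $(g_s,X_s)$, $0\le s\le s_0$, of conformally flat Lorentz metrics and nowhere vanishing lightlike conformal vector fields on $M$, starting at $(g_0,X_0)$, and a $C^{1/2}$ map $\eta:\Gamma\backslash G\to E$ with $s_0|\eta|<1$, such that the following hold for $0<s\le s_0$. Put
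\[
y(h,\vartheta)=\vartheta+s\,\eta(h),\qquad \hat g=|y|^{-2}g_s .
\]

{\rm1)} The map
\[
\Psi(h,\vartheta)=\bigl(h\,d_{-\log|y|},\ y/|y|\bigr)
\]
is a homeomorphism of $M$ taking the orbits of $X_s$ onto the orbits of $X_0$.

{\rm2)} The metric $\hat g$ is invariant under $\Conf(M,g_s)$.

{\rm3)} The continuous metrics in $[g_s]$ invariant under the flow of $X_s$ are the metrics $F(y/|y|)^{-2}\hat g$, where $F$ is a positive continuous function on $S$. None of them is of class $C^\alpha$ with $\alpha>1/2$.
\end{geometrictheorem}

Parts (i) and (ii) of Theorem \ref{main} follow at once. Part (iii) is proved in \S\ref{three}.

\section{Proof of the cocycle theorem}

\subsection{Uniqueness}

The difference of two solutions is continuous and $\Gamma$-invariant on $V\setminus\{0\}$. By Fact \ref{horo} it is constant. Being homogeneous of degree one, it vanishes.

\subsection{Existence}

An affine bundle over $\Gamma\backslash G$ has a smooth section. So there is a smooth map $C:G\to\Hom(V,E)$ with
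\begin{equation}\label{section}
C(\gamma h)=C(h)\circ\gamma^{-1}+u_\gamma .
\end{equation}
The expression $(C(hk)-C(h))\circ h$ is unchanged when $h$ is replaced by $\gamma h$. By cocompactness there is a constant $K$ such that
\begin{equation}\label{bound}
\bigl|(C(hk)-C(h))\,hv\bigr|\le K|v|
\end{equation}
for all $h\in G$, all $v\in V$, and all $k\in\{d_t,\,n_t,\,n^-_t:\ |t|\le1\}$.

Since $he_1=hd_t(e^{-t}e_1)$, inequality \eqref{bound} gives
\[
|C(hd_{t'})he_1-C(hd_t)he_1|\le Ke^{-t}\qquad(t\le t'\le t+1).
\]
Hence the limit $\tilde c(h)=\lim_{t\to+\infty}C(hd_t)he_1$ exists, is continuous in $h$, and satisfies
\begin{equation}\label{rate}
|\tilde c(h)-C(hd_t)he_1|\le2Ke^{-t}.
\end{equation}

We have $n_\tau e_1=e_1$ and $n_\tau d_t=d_tn_{\tau e^{-2t}}$. So \eqref{bound} also gives $\tilde c(hn_\tau)=\tilde c(h)$, and we may write $\tilde c(h)=c(he_1)$. The identity $\tilde c(hd_t)=e^t\tilde c(h)$ says that $c$ is homogeneous. Equation \eqref{equation} follows from \eqref{section}.

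\subsection{H\"older continuity}

Let $a=he_1$ and $b=he_2$, and let $0<|\delta|\le1$. Define $t\ge0$ by $e^{-2t}=|\delta|$, and put $h'=hn^-_\delta$. Then
\[
h'd_t=hd_t\,n^-_{\pm1},\qquad h'e_1=a+\delta b=hd_t\bigl(e^{-t}(e_1\pm e_2)\bigr).
\]
Write
\begin{align*}
c(a+\delta b)-c(a)={}&\bigl[c(h'e_1)-C(h'd_t)h'e_1\bigr]+\bigl[C(hd_t)a-c(a)\bigr]\\
&+\bigl(C(h'd_t)-C(hd_t)\bigr)h'e_1+\delta\,C(hd_t)b .
\end{align*}
The first three terms are $O(e^{-t})$ by \eqref{rate} and \eqref{bound}.

For the last term, use $b=hd_j(e^je_2)$ and sum \eqref{bound} over the integers $0\le j\le t$. This gives $|C(hd_t)b-C(h)b|=O(e^t)$. So the last term is also $O(e^{-t})$, locally uniformly in $h$.

Thus $c(a+\delta b)-c(a)=O(|\delta|^{1/2})$ locally uniformly. Together with homogeneity, this shows that $c$ is locally $C^{1/2}$.

\subsection{The exponent is optimal}

Suppose that $c(a+\delta b)-c(a)=o(|\delta|^{1/2})$ for some basis $(a,b)$. After rescaling $b$ we have $a=he_1$ and $b=he_2$ with $h\in G$. Write $hd_t=\gamma_th_t$, where $\gamma_t\in\Gamma$ and $h_t$ stays in a compact set. By homogeneity and \eqref{equation}, for every $\tau\in\R$,
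\begin{align*}
e^t\bigl(c(a+\tau e^{-2t}b)-c(a)\bigr)
&=c\bigl(hd_t(e_1+\tau e_2)\bigr)-c(hd_te_1)\\
&=c\bigl(h_t(e_1+\tau e_2)\bigr)-c(h_te_1)+\tau\,u_{\gamma_t}(\gamma_th_te_2).
\end{align*}
The left side tends to $0$ as $t\to+\infty$. Pass to a sequence along which $h_t\to h_\infty$. Then $\tau\mapsto c(h_\infty(e_1+\tau e_2))$ is a pointwise limit of affine functions, hence affine.

So $c$ is linear on an open half-plane $\Pi$. By \eqref{equation} it is linear on every $\gamma\Pi$. These half-planes cover $V\setminus\{0\}$, by Fact \ref{horo}. Since $V\setminus\{0\}$ is connected, $c$ is the restriction of a linear map. Then \eqref{equation} says that $u$ is a coboundary, a contradiction. \qed

\section{Construction of the metrics}

\subsection{The group $J$}

For $A\in\Hom(V,E)$ define $A^*:E\to V$ by $\omega(a,A^*x)=\langle Aa,x\rangle$. For $\tau\in\R$ put
\[
N_{A,\tau}(a,x,b)=\bigl(a,\ x+Aa,\ b+A^*(x+\tfrac12Aa)+\tau a\bigr).
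\]
Substitution shows that $N_{A,\tau}$ preserves $Q$.

The endomorphism $T=\frac12(A^*A'-A'^*A)$ of $V$ satisfies $\omega(a,Ta)=0$ for all $a$. It is therefore a scalar, and
\[
N_{A,\tau}N_{A',\tau'}=N_{A+A',\,\tau+\tau'+T}.
\]
So these maps form a group $H$, diffeomorphic to $\Hom(V,E)\times\R$.

Let $G$ act by $\gamma(a,x,b)=(\gamma a,x,\gamma b)$. Then $\gamma N_{A,\tau}\gamma^{-1}=N_{A\gamma^{-1},\tau}$, and we obtain a group $J=G\ltimes H\subset O(Q)$. The subgroup $\varphi^t=N_{0,t}$ is central in $J$. The quotient $J/\{\varphi^t\}=G\ltimes\Hom(V,E)$ is the group induced by $J$ on the coordinates $(a,x)$.

Let $Y\subset\Ein$ be the $J$-invariant open set $\{a\ne0\}$. Given $a\neq0$ and $x$, the equation $Q=0$ determines $b$ up to adding a multiple of $a$. Hence:

\begin{fact}\label{principal}
The map $[a,x,b]\mapsto[a,x]$ makes $Y$ a principal $\R$-bundle for the action of $\varphi^t$. The generator of $\varphi^t$ is lightlike and does not vanish on $Y$.
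\end{fact}

\subsection{The holonomy}

The action \eqref{action} is a homomorphism $\Gamma\to J/\{\varphi^t\}$. It need not lift to $J$, but it does lift on the fundamental group $\pi$ of $\Gamma\backslash G$.

The group $\pi$ is the preimage of $\Gamma$ in the universal cover $\widetilde G$. We write $\rho_0:\pi\to\Gamma\subset J$ for the projection. The manifold $\Gamma\backslash G$ is a circle bundle of Euler number $k=\pm(p-1)\neq0$ over the surface $\Gamma\backslash G/SO(2)$. Therefore
\[
\pi=\Bigl\langle\alpha_1,\beta_1,\dots,\alpha_p,\beta_p,z\ \Bigm|\ z\text{ central},\ \prod_i[\alpha_i,\beta_i]=z^k\Bigr\rangle,
\qquad \ker\rho_0=\langle z\rangle .
\]
Choose lifts $\rho(\alpha_i),\rho(\beta_i)\in J$ of the images of the generators in $J/\{\varphi^t\}$. The product of their commutators equals $\varphi^\tau$ for some $\tau$. Putting $\rho(z)=\varphi^{\tau/k}$ defines a homomorphism $\rho:\pi\to J$ that induces \eqref{action}.

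\subsection{The developing map}

The group $\pi$ acts on $H$ by $N\mapsto\rho(\gamma)N\rho_0(\gamma)^{-1}$. The associated bundle over $\Gamma\backslash G$ has contractible fibre, hence a smooth section. So there is a smooth map $f:\widetilde G\to H$ with
\[
f(\gamma h)=\rho(\gamma)f(h)\rho_0(\gamma)^{-1}\qquad(\gamma\in\pi).
\]
Write $f(h)=N_{C(h),\tau(h)}$. The map $C$ is invariant under $z$, so it is defined on $G$, and it satisfies \eqref{section}.

For $s>0$, conjugation by the element $(a,x,b)\mapsto(a/s,x,sb)$ of $O(Q)$ fixes $G$ pointwise and sends $N_{A,\tau}$ to $N_{sA,s^2\tau}$. Let $\rho_s$ and $f_s$ be the corresponding conjugates of $\rho$ and $f$. They extend smoothly to $s=0$, with values $\rho_0$ and $f_0=1$. The representation $\rho_s$ induces the action \eqref{action} for the cocycle $su$.

Define, on $\widetilde G\times S$,
\[
\sigma_s(h,\vartheta)=f_s(h)\,\sigma_0(h,\vartheta)\in\mathcal C,\qquad D_s=[\sigma_s]\in Y .
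\]
Both maps are $\rho_s$-equivariant. The first two coordinates of $\sigma_s$ are
\begin{equation}\label{coordinates}
a=he_1,\qquad x=\vartheta+s\,C(h)he_1 .
\end{equation}

The map $D_0$ is a local diffeomorphism. For small $s$, the map $D_s$ is therefore a local diffeomorphism along a compact fundamental set for $\pi$, hence everywhere by equivariance. So
\[
g_s=\sigma_s^*Q
\]
descends to a smooth conformally flat Lorentz metric on $M$.

Since $\varphi^t$ commutes with $\rho_s(\pi)$, the pull-back by $D_s$ of its generator descends to a conformal vector field $X_s$ on $M$. By Fact \ref{principal} it is lightlike and nowhere zero. Both $g_s$ and $X_s$ depend smoothly on $s$, including at $s=0$.

\subsection{The continuous metric}

Let $c$ be given by Theorem \ref{cocycle}, and put
\[
\eta(h)=C(h)he_1-c(he_1).
\]
By \eqref{equation} and \eqref{section}, $\eta$ is $\Gamma$-invariant. It is of class $C^{1/2}$. We take $s_0$ so small that $s_0|\eta|<1$ and that $D_s$ is a local diffeomorphism for $s\le s_0$.

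On the cone $\{a\ne0\}$ consider the homogeneous function
\[
\mathbf y(a,x,b)=x-s\,c(a).
\]
It is invariant under $\rho_s(\pi)$ and under $\varphi^t$. By \eqref{coordinates},
\[
\mathbf y\circ\sigma_s=\vartheta+s\eta(h)=y .
\]
This never vanishes, and it is positive when $n=3$. So $\hat g=|y|^{-2}g_s$ is the metric \eqref{scale} associated with $r=|\mathbf y|$. It is of class $C^{1/2}$ and is invariant under the flow of $X_s$.

\section{Proof of the geometric theorem}

\subsection{The orbits}

The left-invariant form $\beta=\omega(he_2,d(he_2))$ on $G$ measures the rotation of the ray $\R_{>0}\,he_2$. It descends to $M$, and $\beta(X_0)=-2$. Decreasing $s_0$, we may assume that $\beta(X_s)$ vanishes nowhere for $s\le s_0$. We now fix $s\in(0,s_0]$.

The formula for $\Psi$ defines a continuous $\Gamma$-equivariant map of $G\times S$. Write $\Psi(h,\vartheta)=(h',\vartheta')$. Then
\begin{equation}\label{psi}
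(h'e_1,\vartheta')=\bigl(a/|y|,\ y/|y|\bigr),\qquad \R_{>0}\,h'e_2=\R_{>0}\,he_2 .
\end{equation}

\begin{lemma}
The map $\Psi$ is locally injective. Locally, two points lie on the same orbit segment of $X_s$ if and only if their images lie on the same orbit segment of $X_0$.
\end{lemma}

\begin{proof}
The orbits of $X_0$ in $G\times S$ are the level sets of $(h',\vartheta')\mapsto(h'e_1,\vartheta')$.

Since $x=y+sc(a)$ and $c$ is homogeneous, the pair $(a/|y|,y/|y|)$ and the ray $[a,x]$ determine each other. By Fact \ref{principal}, in a small flow box of $X_s$ the level sets of $[a,x]$ are exactly the orbit segments. With \eqref{psi}, this proves the second assertion.

Along such a segment the ray $\R_{>0}\,he_2$ turns strictly monotonically, because $\beta(X_s)\ne0$. Since $\Psi$ preserves this ray, $\Psi$ is injective on a small enough flow box.
\end{proof}

By invariance of domain, $\Psi$ induces a local homeomorphism of the closed connected manifold $M$, hence a covering. Replacing $\eta$ by $t\eta$, $0\le t\le1$, in the formula for $\Psi$ gives a homotopy to the identity. So the covering is onto on fundamental groups, and it is a homeomorphism. By the lemma it takes orbits onto orbits. This proves 1).

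\subsection{The metrics invariant under the flow}

A continuous metric in $[g_s]$ can be written $\phi^{-2}\hat g$ with $\phi$ positive and continuous. It is invariant under the flow if and only if $\phi$ is.

By 1) and Fact \ref{horo}, the orbit closures of $X_s$ are the sets $\Psi^{-1}((\Gamma\backslash G)\times\{\vartheta\})$. These are the level sets of $y/|y|$. So $\phi$ is invariant if and only if $\phi=F(y/|y|)$ for a positive continuous function $F$ on $S$. This is the first assertion of 3).

Extend $F$ to $\R_{>0}\,S$ as a homogeneous function of degree one. The invariant metric is then the metric \eqref{scale} associated with
\[
R(a,x)=F\bigl(x-s\,c(a)\bigr).
\]

Suppose that this metric is of class $C^\alpha$, with $1/2<\alpha\le1$. Then $R\circ\sigma_s$ is locally $C^\alpha$. The map $(\lambda,m)\mapsto\lambda\sigma_s(m)$ is a local diffeomorphism into $\mathcal C$, and the projection $(a,x,b)\mapsto(a,x)$ is a submersion on the part of $\mathcal C$ where $a\neq0$. So $R$ is $C^\alpha$ near each point \eqref{coordinates}.

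Fix $h\in G$ and put $a=he_1$, $b=he_2$. By compactness of $S$ there is a constant $K'$ such that, for all small $\delta$ and all $\vartheta\in S$,
\[
\bigl|R(a+\delta b,x)-R(a,x)\bigr|\le K'|\delta|^\alpha,\qquad x=\vartheta+sC(h)a .
\]
With $v_\delta=s\bigl(c(a+\delta b)-c(a)\bigr)$ and $y=\vartheta+s\eta(h)$, this reads
\begin{equation}\label{translate}
|F(y-v_\delta)-F(y)|\le K'|\delta|^\alpha .
\end{equation}

If $n=3$, then $F$ is linear on the positive half-line, and the left side of \eqref{translate} equals $F(1)|v_\delta|$.

If $n\ge4$, then $y$ takes every direction in $E$ as $\vartheta$ runs through $S$, because $s|\eta|<1$. When $v_\delta\neq0$, choose $\vartheta$ so that $y$ is a positive multiple of $-v_\delta$. The left side of \eqref{translate} then equals $F(y/|y|)\,|v_\delta|$.

In both cases $|v_\delta|\le K'|\delta|^\alpha/\min_SF$. Since $s>0$ and $\alpha>1/2$, this contradicts Theorem \ref{cocycle}. This proves 3).

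\subsection{The full conformal group}\label{full}

Let $V_b=\{a=0,\ x=0\}$. Its orthogonal is $V_b^\perp=\{a=0\}$.

\begin{lemma}\label{plane}
The plane $V_b$ is the only two-dimensional subspace of $V\oplus E\oplus V$ that is invariant and irreducible under $\rho_s(\pi)$.
\end{lemma}

\begin{proof}
The group acts on $V_b$ through $\Gamma$, hence irreducibly. Let $P$ be any invariant irreducible plane.

Suppose $P\subset V_b^\perp$. The group acts trivially on $V_b^\perp/V_b=E$, so $P$ projects to zero in $E$, and $P=V_b$.

Otherwise $P\cap V_b^\perp=0$, by irreducibility. The projection of $P$ to $V\oplus E$ is then the graph of a linear map, invariant under the action \eqref{action} for the cocycle $su$. This makes $su$ a coboundary, which is false.
\end{proof}

Let $\psi\in\Conf(M,g_s)$, and lift it to a map $\tilde\psi$ of the universal cover of $M$. We regard $D_s$ as defined on this cover. Its holonomy group is still $\rho_s(\pi)$. By Liouville's theorem,
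\[
D_s\circ\tilde\psi=\Phi\circ D_s
\]
for some $\Phi\in O(Q)$, and $\Phi$ normalizes $\rho_s(\pi)$.

By Lemma \ref{plane}, $\Phi$ preserves $V_b$ and $V_b^\perp$. It therefore induces on $V\oplus E$ a map
\[
\overline\Phi(a,x)=(La,\ Ox+Ba),\qquad L\in GL(V),\quad O\in O(E),\quad B\in\Hom(V,E),
\]
which normalizes the image of $\Gamma$ under the action \eqref{action} for $su$.

The image under $\overline\Phi$ of the graph of $sc$ is again an invariant graph of a continuous homogeneous map. By the uniqueness in Theorem \ref{cocycle}, it is the same graph:
\begin{equation}\label{graph}
s\,c(La)=O\bigl(s\,c(a)\bigr)+Ba .
\end{equation}
Consequently $\mathbf y\circ\Phi=O\,\mathbf y$, so $|\mathbf y|\circ\Phi=|\mathbf y|$. Thus $\psi$ preserves $\hat g$. This proves 2) and completes the proof of Theorem \ref{geometric}. \qed

\begin{remark}
Apply Lemma \ref{plane} in the same way to a conformal diffeomorphism between two of our examples. The resulting $L$ conjugates one lattice to the other. Varying $\Gamma$ therefore gives uncountably many pairwise inequivalent examples on the same manifold.
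\end{remark}

\subsection{Dimension three}\label{three}

We prove Theorem \ref{main}(iii). By Theorem \ref{geometric}, the flow of $X_s$ is topologically orbit equivalent to the horocycle flow on $\Gamma\backslash G$. Hence it is minimal.

For a flow without fixed points on a closed manifold, finite invariant measures correspond to invariant transverse measures of the orbit foliation. So unique ergodicity is also preserved by orbit equivalence. The invariant measure is therefore, up to a constant factor,
\[
\operatorname{vol}(\hat g)=(1+s\eta)^{-3}\operatorname{vol}(g_s).
\]
By Theorem \ref{cocycle}, $c$ is nowhere differentiable. The same is true of $\eta$, and hence of this density.

Finally, consider a one-parameter group of conformal transformations. Its lift gives a one-parameter subgroup of $O(Q)$ commuting with $\rho_s(\pi)$. Let $\Phi$ be an element of this subgroup, and use the notation of \S\ref{full}.

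The map $L$ commutes with $\Gamma$, so it is a scalar $\lambda$. By connectedness, $\lambda>0$ and $O=1$. Equation \eqref{graph} becomes $(\lambda-1)\,sc=B$. Since $c$ is not linear, $\lambda=1$ and $B=0$.

Thus $\Phi(a,x,b)=(a,x,b+T(a,x,b))$ with $T$ linear. Invariance of $Q$ gives $\omega(a,T(a,x,b))=0$ identically. This forces $T(a,x,b)=\tau a$ for some $\tau\in\R$, that is, $\Phi=\varphi^\tau$. So every conformal vector field on $M$ is a constant multiple of $X_s$. \qed

\begin{thebibliography}{Ghy}

\bibitem[Bar]{Bar} T. Barbot, \emph{Three-dimensional Anosov flag manifolds}, Geom. Topol. 14 (2010), 153--191.

\bibitem[DG]{DG} G. D'Ambra, M. Gromov, \emph{Lectures on transformation groups: geometry and dynamics}, Surveys in Differential Geometry (Cambridge, MA, 1990), Lehigh Univ., 1991, 19--111.

\bibitem[Fer]{Fer} J. Ferrand, \emph{Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes}, M\'em. Acad. Royale Belgique 39 (1971), 1--44.

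\bibitem[Fr1]{Fr1} C. Frances, \emph{Sur les vari\'et\'es lorentziennes dont le groupe conforme est essentiel}, Math. Ann. 332 (2005), 103--119.

\bibitem[Fr2]{Fr2} C. Frances, \emph{About pseudo-Riemannian Lichnerowicz conjecture}, Transform. Groups 20 (2015), 1015--1022; arXiv:1211.0635.

\bibitem[FM]{FM} C. Frances, K. Melnick, \emph{The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds}, arXiv:2108.07215.

\bibitem[Fur]{Fur} H. Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Lecture Notes in Math. 318, Springer, 1973, 95--115.

\bibitem[Ghy]{Ghy} \'E. Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 251--270.

\bibitem[Gol]{Gol} W. Goldman, \emph{Nonstandard Lorentz space forms}, J. Differential Geom. 21 (1985), 301--308.

\bibitem[Hed]{Hed} G. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. 2 (1936), 530--542.

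\bibitem[MP]{MP} K. Melnick, V. Pecastaing, \emph{The conformal group of a compact simply connected Lorentzian manifold}, J. Amer. Math. Soc. 35 (2022), 81--122.

\bibitem[Ob]{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971/72), 247--258.

\bibitem[Pec]{Pec} V. Pecastaing, \emph{Lorentzian manifolds with a conformal action of $SL(2,\mathbf R)$}, Comment. Math. Helv. 93 (2018), 401--439.

\end{thebibliography}

\end{document}
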